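\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\allowdisplaybreaks

\newcommand{\e}{\mathcal E}
\newcommand{\he}{\hat{\mathcal E}}
\newcommand{\sk}{\mathcal E^{\mathrm{skew}}}
\newcommand{\F}{\mathcal F}
\newcommand{\Fc}{\mathcal F_{\mathrm c}}
\newcommand{\Fl}{\mathcal F_{\mathrm{loc}}}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

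\begin{document}
\title{Harnack Inequalities and the Sector Condition\\ in Non-symmetric Dirichlet Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a non-symmetric diffusion whose symmetric part satisfies volume doubling and the Poincar\'e inequality. We prove that it satisfies the scale-invariant parabolic Harnack inequality if and only if it satisfies the sector condition. We also determine all semigroups with two-sided Gaussian bounds on such a space. In inner uniform domains, this gives the boundary Harnack principle under the sector condition alone, and a converse to the Dirichlet heat kernel estimates of P.~Gyrya and L.~Saloff-Coste.
\end{abstract}

\section*{Introduction}

A non-symmetric diffusion can resemble a symmetric one in more than one sense. Let $L$ generate a diffusion with invariant measure $\mu$ on a metric space, and put $\e(f,g)=-\int (Lf)g\,d\mu$. Two properties that express such a resemblance are the following.
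\begin{enumerate}
\item The (strong) \emph{sector condition} holds if there is a constant $K$ such that
\[ |\e(f,g)|\le K\,\e(f,f)^{1/2}\,\e(g,g)^{1/2}\quad\text{for all } f,g. \]
\item The scale-invariant \emph{parabolic Harnack inequality} holds if there is a constant $H$ such that, for all $x,r,s$, every bounded non-negative solution of $\partial_tu=Lu$ in $(s-4r^2,s)\times B(x,2r)$ satisfies
\begin{equation}\tag{PHI}
\sup_{(s-3r^2,\,s-2r^2)\times B(x,r)}u\ \le\ H\inf_{(s-r^2,\,s)\times B(x,r)}u .
\end{equation}
\end{enumerate}
Property (i) is the scale-invariant version of the $L^2$ hypothesis on which the theory of non-symmetric Dirichlet forms rests (\cite{MR}). Property (ii) is pointwise, and it is the starting point for estimates of heat kernels and of boundary behavior.

For symmetric diffusions, Grigor'yan (\cite{Gri}) and Saloff-Coste (\cite{SC92}) showed that (PHI) is equivalent to volume doubling together with the Poincar\'e inequality. Sturm (\cite{Stu}) extended this to Dirichlet spaces, and spaces with these properties are said to be of \emph{Harnack type}. The scale-invariant boundary Harnack principle was proved for uniform and inner uniform Euclidean domains in \cite{Aik,ALM,Anc}, in Harnack-type spaces in \cite{GSC}, and for symmetric forms satisfying the elliptic Harnack inequality in \cite{BM}.

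Lierl and Saloff-Coste proved (PHI) and the boundary Harnack principle for non-symmetric forms on Harnack-type spaces (\cite{LSC2,LSC1}). Besides a sector condition, they assume two weighted inequalities for the skew-symmetric part, which are modelled on operators with bounded coefficients. In $\R^n$, work of Osada (\cite{Osa}), of Seregin, Silvestre, \v Sver\'ak and Zlato\v s (\cite{SSSZ}) and of Qian and Xi (\cite{QX}) led to (PHI) and Gaussian bounds for divergence-free drifts in $BMO^{-1}$; see \cite{LP} for the boundary theory. By a theorem of Maz'ya and Verbitsky (\cite{MV}), these are the drifts that satisfy (i). The Euclidean proofs write the drift as the divergence of a matrix, which has no counterpart in a general Dirichlet space. The Harnack inequalities in all these works are proved under sufficient conditions.

In this paper we show that, on every Harnack-type space, (i) and (ii) are \emph{equivalent}. So no hypothesis on the skew-symmetric part is needed beyond the sector condition, and no weaker hypothesis will do. One need not even start from a form: after a bounded change of weights, every semigroup with two-sided Gaussian bounds comes from a sectorial, strongly local Dirichlet form.

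The implication from (i) to (ii) combines Moser's method with Widman's hole filling (\cite{Wid}). The main work is the converse. We reduce it to a square function estimate of the kind that occurs in the Kato problem (\cite{AHLMT}). The Euclidean proof of that estimate compares a function with affine functions. Our space has no coordinates, and the number of independent directions may change with the location and the scale. We work instead with $k$-tuples of harmonic functions that stay independent over a range of scales, and argue by downward induction on $k$. The induction can start because $k$ cannot be large for long, by the dimension count of Colding--Minicozzi and Kleiner (\cite{CM,Kle}).

Our main results are Theorems \ref{thm:main} and \ref{thm:semigroup}. On a manifold, the first one and its boundary application read as follows.

\begin{theorem}\label{thm:intro}
Let $(M,\mu)$ be a complete non-compact weighted Riemannian manifold with volume doubling and the Poincar\'e inequality. Let $b$ be a locally bounded vector field with $\operatorname{div}_\mu b=0$, and let $L=\Delta_\mu+b\cdot\nabla$. The following are equivalent.
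\begin{enumerate}
\item $\big|\int (b\cdot\nabla f)\,g\,d\mu\big|\le K\|\nabla f\|_2\|\nabla g\|_2$ for some $K$ and all $f,g\in C_c^\infty(M)$.
\item $L$ satisfies \emph{(PHI)}.
\item The heat kernel of $L$ has two-sided Gaussian bounds.
\end{enumerate}
In this case $L$ satisfies the scale-invariant boundary Harnack principle in every inner uniform domain of $M$.
\end{theorem}

In particular, the divergence-free drifts for which (PHI) holds form a vector space. This space does not change if $\Delta_\mu$ is replaced by another symmetric, uniformly elliptic operator in divergence form.

Section \ref{sec:prelim} collects known facts about Harnack-type spaces. Section \ref{sec:forms} introduces the forms that we consider and proves that the sector condition is sufficient. Section \ref{sec:square} contains the square function estimate, and Section \ref{sec:nec} deduces the main results from it. Section \ref{sec:BHP} treats inner uniform domains.

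\section{Preliminaries}\label{sec:prelim}

\subsection{Harnack-type spaces}

Let $X$ be a connected, locally compact, separable metrizable space with a Radon measure $\mu$ of full support. Let $(\he,\F)$ be a symmetric, strongly local, regular Dirichlet form on $L^2(X,\mu)$ with generator $\Delta$, and write $\he(f)=\he(f,f)$. For $U$ open, $\Fc(U)$ consists of the elements of $\F$ with compact support in $U$, $\F^0(U)$ is its closure in $\F$, and $\Fl(U)$ is the local Dirichlet space. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2$, and $\av fA$ for the mean of $f$ over $A$. Inequalities between functions hold almost everywhere.

Throughout, the space is of \emph{Harnack type}. By this we mean that the intrinsic distance $d$ of $\he$ is finite and induces the topology, that $(X,d)$ is complete and unbounded, and that every ball $B=B(x,r)$ satisfies
\[ \mu(2B)\le C_D\,\mu(B),\qquad \int_B|f-\av fB|^2d\mu\le C_P\,r^2\int_{2B}d\hat\Gamma(f,f)\quad(f\in\F), \]
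where $\hat\Gamma$ is the energy measure. Unless stated otherwise, the constants $c,C$ and those implicit in $\lesssim$ and $\asymp$ depend only on $C_D$, $C_P$ and the constants in the hypotheses at hand. Put
\[ \osc(f;B)=r^{-1}\av{|f-\av fB|^2}{B}^{1/2}. \]
We use the following known facts.

\begin{itemize}
\item[(H1)] $X$ is geodesic, closed balls are compact, and $\mu(X)=\infty$. The heat kernel $\hat p$ of $\he$ is conservative, and $p=\hat p$ satisfies, for all $t>0$,
\begin{equation}\tag{G}
\frac{c}{\mu(B(x,\sqrt t))}\,e^{-Cd(x,y)^2/t}\le p(t,x,y)\le\frac{C}{\mu(B(x,\sqrt t))}\,e^{-c\,d(x,y)^2/t}.
\end{equation}
If $f\in\F$ is supported in a ball of radius $r$, then $\|f\|^2\lesssim r^2\he(f)$. See \cite{Stu,GSC}.

\item[(H2)] Compactly supported Lipschitz functions are dense in $\F$. The energy measures have densities $\Gamma(f,g)$, and $|\nabla f|:=\Gamma(f,f)^{1/2}$ is comparable to the minimal weak upper gradient (\cite{KoZ}). Hence, by \cite{KeZ} and \cite{HK}, there is $q_0\in(1,2)$ such that
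\[ \osc(f;B)\lesssim\av{|\nabla f|^{q_0}}{B}^{1/q_0}\qquad\text{for all balls $B$ and } f\in\F. \]

\item[(H3)] Call $u\in\F$ \emph{harmonic} in $B$ if $\he(u,\phi)=0$ for all $\phi\in\F^0(B)$. This word will always refer to $\he$. There is $q_1>2$ such that every such $u$ satisfies
\[ \av{|\nabla u|^{q_1}}{\frac12B}^{1/q_1}\lesssim\osc(u;B). \]
This follows from Caccioppoli's inequality, (H2) and Gehring's lemma; see \cite[Section 2.1]{AC}.

\item[(H4)] If $\psi$ is an even Schwartz function whose Fourier transform is supported in $[-a,a]$, then $\psi(r\sqrt{-\Delta})$ enlarges supports by at most $ar$ (\cite{Sik}).
\end{itemize}

We also use the \emph{iteration lemma} (\cite[Lemma V.3.1]{Gia}). Let $Y\ge0$ be bounded on $[0,1]$ and let $\vartheta<1$. If $Y(a)\le\vartheta Y(b)+M(b-a)^{-\gamma}$ whenever $a<b$, then $Y(0)\le C(\vartheta,\gamma)M$.

\begin{example}
Non-compact complete manifolds with non-negative Ricci curvature, non-compact Lie groups of polynomial growth with a sub-Laplacian, and the completions of unbounded inner uniform domains with the Neumann form are of Harnack type. See \cite{SC02,GSC}.
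\end{example}

\subsection{Dyadic cubes}

By Christ's theorem (\cite{Chr}), there are $\delta\in(0,\frac1{100})$, radii $r_j=r_0\delta^j$, and nested partitions $\D_j$, $j\in\Z$, of $X$ (up to null sets) into open \emph{cubes}, with the following properties. Each $Q\in\D_j$ has a ball $B_Q$ of radius $r_Q=r_j$ such that $cB_Q\subset Q\subset\frac18B_Q$, and
\begin{equation}\label{eq:thin}
\mu\{x\in Q:d(x,X\setminus Q)\le t\,r_Q\}\le Ct^{c}\mu(Q),\qquad t>0.
\end{equation}
For cubes, $R\subset Q$ means that $R$ is $Q$ or a descendant of $Q$. If $R$ is a strict descendant, then $2B_R\subset\frac14B_Q$. The $m$-th ancestor of $Q$ is $Q^{(m)}$. A \emph{tree} is a finite family of cubes which has a largest member, its \emph{top}, and contains every cube between a member and the top.

We measure the slope of $f\in\F$ at $Q$ by the Hilbert norm
\[ |f|_Q^2=\sum_{m\ge0}2^{-m}\osc(f;B_{Q^{(m)}})^2 . \]
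If $R$ is a child of $Q$, then
\begin{equation}\label{eq:child}
|f|_R^2=\osc(f;B_R)^2+\tfrac12|f|_Q^2\lesssim|f|_Q^2 .
\end{equation}
Let $\mathcal M$ be the uncentered maximal operator. By (H2), we have $|f|_Q\lesssim\inf_Q\mathcal M(|\nabla f|^{q_0})^{1/q_0}$. A family of numbers $\nu_Q\ge0$ is \emph{Carleson} if $\sum_{Q\subset P}\nu_Q\lesssim\mu(P)$ for all cubes $P$. It is enough to check this when $\nu_P\neq0$. Carleson's lemma and the maximal theorem give, for such a family,
\begin{equation}\label{eq:carl}
\sum_Q\nu_Q|f|_Q^2\lesssim\he(f),\qquad f\in\F .
\end{equation}
In particular, $\sum|f|_Q^2\mu(Q)\lesssim\he(f)$ for any family of disjoint cubes.

\section{The form $\e$}\label{sec:forms}

\subsection{Diffusion forms}

To ask whether the sector condition is necessary, we need a class of forms in which it may fail.

\begin{definition}
A bilinear form $\e$ on $\Fc(X)$ is a \emph{diffusion form} if
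\begin{itemize}
\item[(D1)] $C_1^{-1}\he(f)\le\e(f,f)\le C_1\he(f)$ for some constant $C_1$ and all $f$;
\item[(D2)] $\e(f,g)=\e(g,f)=0$ whenever $f$ is constant near the support of $g$;
\item[(D3)] for each ball $B$ there is a least $K_B<\infty$ with $|\e(f,g)|\le K_B\,\he(f)^{1/2}\he(g)^{1/2}$ for all $f,g\in\Fc(B)$.
\end{itemize}
It is \emph{sectorial} if $K:=\sup_BK_B<\infty$.
\end{definition}

Condition (D3) is only qualitative. The form $\int\nabla f\cdot\nabla g\,d\mu-\int(b\cdot\nabla f)g\,d\mu$ of Theorem \ref{thm:intro} is a diffusion form, and so is the adjoint $\e^*(f,g)=\e(g,f)$ of any diffusion form. By (D2), $\e(f,g)$ is defined for $f\in\Fl(U)$ and $g\in\Fc(U)$.

If $u$ is Lipschitz with compact support, then $\e((u-\epsilon)^+,u^-)=0$ by (D2). Truncation is continuous on $\F$, so $\e(u^+,u^-)=0$ for all $u\in\Fc(X)$. That is,
\begin{equation}\label{eq:disj}
\e(f,g)=0\qquad\text{if } f,g\ge0\text{ and } fg=0 .
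\end{equation}
With (D2), this gives the Markov property. Thus a sectorial diffusion form, extended to $\F$ by continuity, is the same thing as a strongly local Dirichlet form with domain $\F$ that satisfies (D1) and the strong sector condition. For any diffusion form, the symmetric part $\e^{\mathrm{sym}}$ extends to a strongly local Dirichlet form whose energy measure satisfies $d\Gamma^{\mathrm{sym}}(u,u)\asymp|\nabla u|^2d\mu$ (\cite{Mos}). Let $\sk=\e-\e^{\mathrm{sym}}$.

Part (i) of the next lemma is Le Jan's chain rule; see \cite{HMS}. We include a proof.

\begin{lemma}\label{lem:calc}
Let $\e$ be a diffusion form and $U$ an open set.
\begin{enumerate}
\item If $u\in\Fl(U)$ and $\phi\in\Fc(U)$ are bounded and $\Phi\in C^2(\R)$, then $\sk(\Phi(u),\phi)=\sk(u,\Phi'(u)\phi)$. Hence
\[ \e(u,\Phi'(u)\phi)=\e(\Phi(u),\phi)+\int\phi\,\Phi''(u)\,d\Gamma^{\mathrm{sym}}(u,u). \]
\item Let $0\le w\in\Fl(U)$ and $f\in L^2$. Suppose that $\e(w,\psi)=(f,\psi)$ for every non-negative $\psi\in\Fc(U)$ that is bounded by a multiple of $w$. Then $\e(w,\phi)\le(f1_{\{w>0\}},\phi)$ for every non-negative $\phi\in\Fc(U)$.
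\end{enumerate}
\end{lemma}

\begin{proof}
In this proof constants may depend on $K_B$ for a large ball $B$.

(i) For compactly supported Lipschitz functions, let
\[ T(f,g,h)=\sk(fg,h)+\sk(gh,f)+\sk(hf,g). \]
This is symmetric in $f,g,h$, and it vanishes if $f$ is constant near the support of $h$. Split $h$ by a Lipschitz partition of unity at scale $\epsilon$. On each piece, subtract constants from $f$ and $g$, cut them off, and apply (D3). Letting $\epsilon\to0$ gives
\[ |T(f,g,h)|\le C\Lip(f)\Lip(g)\|h\|_1 . \]
So $T(f,f,h)=\int h\,\tau_f\,d\mu$ for a locally bounded function $\tau_f$. Put $f_\epsilon=\operatorname{dist}(f+a,\epsilon\Z)-\operatorname{dist}(a,\epsilon\Z)$. For almost every $a$, the function $f_\epsilon$ is locally $\pm f$ plus a constant off a closed null set, so $\tau_{f_\epsilon}=\tau_f$. Therefore $T(f,f,h)=T(f_\epsilon,h,f_\epsilon)=O(\epsilon)$, and $T=0$ by polarization. This is the Leibniz rule for $\sk$. The chain rule follows for polynomials $\Phi$, and then in general by approximation.

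(ii) Let $z=(\phi-w/\epsilon)^+$. By \eqref{eq:disj}, $\e(\phi-w/\epsilon,z)=\e(z,z)$. Hence
\[ \e(w,z)=\epsilon\big(\e(\phi,z)-\e(z,z)\big)\le C\epsilon\,\he(\phi). \]
Apply the hypothesis to $\psi=\phi-z=\phi\wedge(w/\epsilon)$ and let $\epsilon\to0$.
\end{proof}

For a ball $B$ and $r>0$, let $J_r^Bf$ be the unique $u\in\F^0(B)$ with
\begin{equation}\label{eq:res}
r^2\e(u,\phi)+(u,\phi)=(f,\phi)\qquad\text{for all }\phi\in\F^0(B).
\end{equation}
Testing with truncations shows that $J_r^B$ and its adjoint are sub-Markovian and increase with $B$. As $B\uparrow X$ they converge strongly to the resolvent $J_r=(I-r^2L)^{-1}$ of a strongly continuous contraction semigroup $P_t=e^{tL}$, and to its adjoint. We call $P_t$ the \emph{semigroup of $\e$}. The functions $J_r^Bf$ are bounded in $\F$. Hence $u=J_rf$ belongs to $\F$, satisfies the equation in \eqref{eq:res} for all $\phi\in\Fc(X)$, and
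\begin{equation}\label{eq:coer}
r^2\he(J_rf)+r^2\he(J_r^*f)\lesssim(f-J_rf,f),\qquad f\in L^2 .
\end{equation}

Call $v\in\Fl(X)$ an \emph{$r$-solution} in $U$ if $r^2\e(v,\phi)+(v,\phi)=0$ for all $\phi\in\Fc(U)$. For example, $1-J_r^B1$ is an $r$-solution in $B$. If $v$ is an $r$-solution in $B$ and $0\le v\le M$ near $\overline B$, then
\begin{equation}\label{eq:max}
v\le M(1-J_r^B1)\quad\text{in } B .
\end{equation}
Indeed, near $\overline B$ the positive part of the difference is at most $MJ_r^B1$. So it defines an element of $\F^0(B)$, and testing with this element shows that it is zero.

\subsection{Parabolic Harnack inequality}

A \emph{solution} of $\partial_tu=Lu$ in $I\times U$ is a bounded function $u\in L^2_{\mathrm{loc}}(I\to\Fl(U))$ such that $\frac{d}{dt}(u,\phi)+\e(u,\phi)=0$ in the sense of distributions, for all $\phi\in\Fc(U)$. This gives a meaning to (PHI) for any diffusion form.

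\begin{proposition}\label{prop:suff}
A sectorial diffusion form satisfies \emph{(PHI)}. Moreover, there is $\alpha_0>0$ such that
\begin{equation}\label{eq:weak}
\av{u^{\alpha_0}}{\frac12B}^{1/\alpha_0}\lesssim\inf_{\frac12B}u
\end{equation}
for every ball $B$ and every bounded non-negative $u\in\Fl(B)$ with $\e(u,\phi)\ge0$ for all non-negative $\phi\in\Fc(B)$.
\end{proposition}

\begin{proof}
Adding a constant, we may assume that the solution $u$ is bounded away from $0$. By Lemma \ref{lem:calc}(i), for Lipschitz $\phi$ of compact support,
\begin{equation}\label{eq:ito}
\frac d{dt}\int\Phi(u)\phi\,d\mu+\int\phi\,\Phi''(u)\,d\Gamma^{\mathrm{sym}}(u,u)=-\e(\Phi(u),\phi).
\end{equation}

\emph{Powers.} Let $B'\subset B''$ be concentric balls whose radii differ by $h$. Choose $C/h$-Lipschitz cutoffs $\eta,\zeta$ supported in $B''$, with $\eta=1$ on $B'$ and $\zeta=1$ near the support of $\eta$. For bounded $w$, the chain rule and skew-symmetry give
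\[ \sk(w^2,\eta)=2\sk(\zeta w,\eta w)=2\sk((\zeta-\eta)w,\eta w). \]
Both $\zeta-\eta$ and $|\nabla\eta|$ vanish on $B'$. By the sector condition we obtain, for each $\epsilon>0$,
\begin{equation}\label{eq:hole}
|\e(w^2,\eta)|\le\epsilon\int_{B'}|\nabla w|^2d\mu+C_\epsilon\int_{B''\setminus B'}|\nabla w|^2d\mu+\frac{C_\epsilon}{h^2}\int_{B''}w^2d\mu .
\end{equation}
Take $\Phi(u)=u^\alpha$ and $w=u^{\alpha/2}$, where $\alpha\ne0$ stays away from $1$. With $\phi=\eta$, the second term of \eqref{eq:ito} is $4(1-\frac1\alpha)\int\eta\,d\Gamma^{\mathrm{sym}}(w,w)$, and $|1-\frac1\alpha|\ge c$.

Let $Z_0=I_0\times B_0\subset Z_1=I_1\times B_1$ be cylinders over concentric balls, whose radii differ by $h$ and whose durations differ by at least $h^2$. They share their initial time if $0<\alpha<1$, and their final time otherwise. Interpolate linearly by cylinders $Z_a$, and let $Y(a)=\iint_{Z_a}|\nabla w|^2$. Integrating \eqref{eq:ito} against a cutoff in time and using \eqref{eq:hole} with $\epsilon$ small, we get for $a<b<1$
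\[ \sup_{I_0}\int_{B_0}w^2d\mu+Y(a)\le C\big(Y(b)-Y(a)\big)+\frac{C}{(b-a)^2h^2}\iint_{Z_1}w^2 . \]
Add $CY(a)$ to both sides and divide by $1+C$. The iteration lemma on $[\frac12,\frac34]$ bounds $Y(\frac12)$. Taking $a=0$ and $b=\frac12$ now gives
\begin{equation}\label{eq:energy}
\sup_{I_0}\int_{B_0}w^2d\mu+\iint_{Z_0}|\nabla w|^2\lesssim h^{-2}\iint_{Z_1}w^2 .
\end{equation}

\emph{The logarithm.} Let $w=-\log u$, $B=B(x,r)$ and $\psi=(1-d(x,\cdot)/r)^+$. Cover $B$ by Whitney balls $B_i=B(x_i,r\psi(x_i)/20)$ such that the $4B_i$ have bounded overlap. Let $\chi_i$ be an associated Lipschitz partition of unity, supported in $2B_i$. In $\e(w,\chi_i\psi^2)$ we may replace $w$ by a cutoff of $w-\av w{4B_i}$. The sector condition and the Poincar\'e inequality give
\[ |\e(w,\chi_i\psi^2)|\lesssim\Big(\int_{4B_i}|\nabla w|^2d\mu\Big)^{1/2}\,\frac{\psi(x_i)}{r}\,\mu(B_i)^{1/2}. \]
Summing, $|\e(w,\psi^2)|\lesssim r^{-1}\mu(B)^{1/2}(\int\psi^2|\nabla w|^2d\mu)^{1/2}$. So \eqref{eq:ito} yields
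\begin{equation}\label{eq:log}
\frac d{dt}\int\psi^2w\,d\mu+c\int\psi^2|\nabla w|^2d\mu\le Cr^{-2}\mu(B).
\end{equation}

For a time-independent supersolution, \eqref{eq:ito} becomes an inequality when $\Phi$ is monotone. It has the right direction to give \eqref{eq:log}, and \eqref{eq:energy} for $\alpha<1$.

Moser's proof of (PHI) and of \eqref{eq:weak} uses the equation only through \eqref{eq:energy} and \eqref{eq:log}. Its other ingredients are the local Sobolev inequality, the weighted Poincar\'e inequality and the Bombieri--Giusti lemma, none of which involves $\e$. See \cite[Sections 5.2--5.4]{SC02} and \cite{Stu}.
\end{proof}

\section{Square function estimates and harmonic frames}\label{sec:square}

This section involves only the reference form $\he$.

\subsection{Slopes of harmonic functions}

\begin{lemma}\label{lem:harm}
There are constants $\theta>0$ and $n_0$ such that the following holds whenever $P$ is a cube and $u\in\F$ is harmonic in $B_P$.
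\begin{enumerate}
\item $\sum_R|u|_R^{q_1}\mu(R)\lesssim|u|_P^{q_1}\mu(P)$ for any disjoint cubes $R\subset P$.
\item There is $\tilde u\in\F$ such that $u-\tilde u$ is constant on $\frac14B_P$ and
\[ \he(\tilde u)+\sum_{Q\subset P}|u-\tilde u|_Q^2\,\mu(Q)\lesssim|u|_P^2\,\mu(P). \]
\item For $f\in\F$, $a\in\R$ and $t\in(0,1)$,
\[ |\av{\Gamma(f,u)}P|\lesssim|u|_P\Big(\frac{1}{t\,r_P}\av{|f-a|^2}P^{1/2}+t^\theta\av{|\nabla f|^2}P^{1/2}\Big). \]
\item For each child $R$ of $P$ there are $n_0$ linear functionals, independent of $u$, such that $|u|_R^2\le\frac34|u|_P^2$ if they all vanish on $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (H2), $|u|_R\lesssim|u|_P+\inf_R\mathcal M(|\nabla u|^{q_0}1_{\frac12B_P})^{1/q_0}$. Apply the maximal theorem and (H3).

(ii) Let $\tilde u=\eta(u-\av u{B_P})$, where $\eta$ is a Lipschitz cutoff between $\frac14B_P$ and $\frac12B_P$. Its energy is bounded by (H3). If $Q$ lies $n$ generations below $P$, then $|u-\tilde u|_Q^2=2^{-n}|u-\tilde u|_P^2\lesssim2^{-n}|u|_P^2$.

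(iii) Let $\eta=\min\{1,d(\cdot,X\setminus P)/(t\,r_P)\}$. Since $u$ is harmonic,
\[ \int_P\Gamma(f,u)\,d\mu=-\int_P(f-a)\Gamma(\eta,u)\,d\mu+\int_P(1-\eta)\Gamma(f,u)\,d\mu . \]
Use H\"older's inequality, (H3) and \eqref{eq:thin}.

(iv) Cover $B_R$ by $n_0(\epsilon)$ balls of radius $\epsilon r_R$ with bounded overlap. If $u$ has mean zero on each of them, then (H2) and (H3) give $\osc(u;B_R)\lesssim\epsilon|u|_P$. Fix $\epsilon$ small and use \eqref{eq:child}.
\end{proof}

\subsection{Harmonic approximation on trees}

A function of finite energy is close to a harmonic function at most scales; see \cite{Hyde} for estimates of this type in metric spaces. We need a version that is localized to a tree.

\begin{lemma}\label{lem:loc}
Let $g\in\F$. There are numbers $\beta_Q\ge0$ with $\sum_Q\beta_Q\lesssim\he(g)$, and functions $h_P\in\F$ harmonic in $B_P$, with the following property. For every tree $S$ with top $P$ there is a decomposition $g=h_P+w+e$ in $\F$ such that
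\[ \he(w)+\sum_{Q\in S}|e|_Q^2\,\mu(Q)\lesssim\beta(S):=\sum_{Q\in S}\beta_Q . \]
In particular, $|g-h_P|_P^2\,\mu(P)\lesssim\beta_P$.
\end{lemma}

\begin{proof}
Let $D=\sqrt{-\Delta}$, which is injective. Take a real $\psi$ as in (H4), with $a=\frac18$ and $\psi(0)=1$. The function $m(\lambda)=\sum_j(r_j\lambda)^2\psi(r_j\lambda)^2$ is bounded above and below on $(0,\infty)$. Put
\[ u_j=(r_jD)^2\psi(r_jD)m(D)^{-1}g,\qquad g_j=\sum_{i\le j}\psi(r_iD)u_i . \]
Then $g_j=\vartheta_j(D)g$, where $0\le\vartheta_j\le1$, $1-\vartheta_j(\lambda)\lesssim(r_j\lambda)^2$ and $\vartheta_j(\lambda)\lesssim(r_j\lambda)^{-2}$. For $Q\in\D_j$ let
\[ \beta_Q=\int_{2B_Q}\big(r_j^{-2}u_j^2+r_j^{-2}(g-g_j)^2+r_j^2(\Delta g_j)^2\big)\,d\mu . \]
The balls $2B_Q$ of one generation have bounded overlap, so the spectral theorem gives $\sum\beta_Q\lesssim\he(g)$.

Let $P\in\D_n$, and let $z$ be the $\he$-orthogonal projection of $g_n$ on $\F^0(B_P)$. Since $\he(z)=(-\Delta g_n,z)$, (H1) gives $\he(z)+r_P^{-2}\|z\|^2\lesssim\beta_P$. With a Lipschitz cutoff $\eta$ between $B_P$ and $2B_P$, define
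\[ h_P=g-\eta(g-g_n+z). \]
On $B_P$ this equals $g_n-z$, which is harmonic there.

Given $S$, let $E_j$ be the union of the balls $2B_Q$ with $Q\in S\cap\D_j$, and set
\[ w_j=\psi(r_jD)(1_{E_j}u_j),\qquad w=z+\sum_{j>n}w_j,\qquad e=g-h_P-w . \]
We have $\sum_jr_j^{-2}\|1_{E_j}u_j\|^2\le\beta(S)$. Since $m$ is bounded, duality gives $\he(w)\lesssim\beta(S)$.

Let $Q\in S\cap\D_j$ and $n<i\le j$. The ancestor of $Q$ in $\D_i$ belongs to $S$, so (H4) shows that $w_i=\psi(r_iD)u_i$ on $B_Q$. Hence $e=g-g_j-\sum_{i>j}w_i$ on $B_Q$, and
\[ \sum_{Q\in S}\osc(e;B_Q)^2\mu(Q)\lesssim\beta(S)+\sum_{j\ge n}\Big(\sum_{i>j}\delta^{i-j}\,\frac{\|w_i\|}{r_i}\Big)^2\lesssim\beta(S). \]
Also $\|e\|^2\lesssim r_P^2\beta(S)$, so $\osc(e;B_{P^{(m)}})^2\mu(P)\lesssim\beta(S)$ for all $m$. The cubes that lie a given number of generations below a cube $R$ have total measure $\mu(R)$. Summing with the weights $2^{-m}$ therefore gives the bound for $e$. The last assertion is the case $S=\{P\}$.
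\end{proof}

\subsection{Induction on frames}

\begin{theorem}\label{thm:Tb}
Let $\gamma_Q$ be seminorms on $\F$, one for each cube. Suppose that
\begin{itemize}
\item[\emph{(T1)}] $\gamma_Q(f)\le C_0|f|_Q$ for all $Q$ and $f$;
\item[\emph{(T2)}] for every $f\in\F$ and $i\in\Z$ there is $b\in\F$ such that, for all $j\in\Z$,
\[ \he(b)+r_i^{-2}\|b-f\|^2\le C_0\he(f),\qquad\sum_{Q\in\D_j}\gamma_Q(b)^2\mu(Q)\le C_0\frac{r_j^2}{r_i^2}\he(f). \]
\end{itemize}
Then $\sum_Q\gamma_Q(g)^2\mu(Q)\lesssim\he(g)$ for all $g\in\F$.
\end{theorem}

Given $g$, the Hahn--Banach theorem provides linear functionals that are dominated by the $\gamma_Q$ and agree with them at $g$. They satisfy (T1) and (T2). So we assume from now on that each $\gamma_Q$ is a linear functional.

\begin{definition}
Let $k\ge0$ and $A\ge1$. A \emph{$(k,A)$-frame} on a tree $T$ with top $P$ is a $k$-tuple $F=(f_1,\dots,f_k)$ of functions in $\F$, harmonic in $B_P$, such that
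\[ A^{-1}|\xi|\le|\xi\cdot F|_Q\le A|\xi|\qquad\text{for all }\xi\in\R^k\text{ and } Q\in T . \]
\end{definition}

Consider the following statement.
\begin{quote}
$(\mathrm S_k)$\quad For each $A$ there is $C(k,A)$ such that $\sum_{Q\in T}\gamma_Q(g)^2\mu(Q)\le C(k,A)\he(g)$ for all $g\in\F$ and all trees $T$ that carry a $(k,A)$-frame.
\end{quote}
Every tree carries the empty frame. By doubling, every finite family of cubes is contained in a bounded number of trees. So the theorem follows from $(\mathrm S_0)$.

\begin{lemma}\label{lem:base}
There is $k_0$, depending only on the space, for which $(\mathrm S_{k_0})$ holds.
\end{lemma}

\begin{proof}
Let $G_Q$ be the Gram matrix of a $(k,A)$-frame for the norm $|\cdot|_Q$. Let $R\in T$ be a child of $Q\in T$. By \eqref{eq:child}, Lemma \ref{lem:harm}(iv) and the min-max principle,
\[ \det G_R\le C^{n_0}(3/4)^{k-n_0}\det G_Q . \]
Choose $k=k_0$ so that the factor is at most $\frac12$. Since $A^{-2k}\le\det G_Q\le A^{2k}$ on $T$, the tree has at most $1+4k\log_2A$ generations. Apply (T1) and \eqref{eq:carl} to each of them.
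\end{proof}

In the next two lemmas we assume $(\mathrm S_{k+1})$ and fix a $(k,A)$-frame $F$ on a tree $T$. Constants may now depend on $k$ and $A$. For $Q\in T$, let $c_Q(g)\in\R^k$ minimize $|g-c\cdot F|_Q$, and let $\lambda_Q(g)$ be the minimum. Then $c_Q$ is linear, $\lambda_Q$ is a seminorm, and
\[ |c_Q(g)|\le A|g|_Q,\qquad\lambda_Q(g)\le|g|_Q . \]
Put $\gamma_Q(F)=(\gamma_Q(f_1),\dots,\gamma_Q(f_k))$, so that $|\gamma_Q(F)|\lesssim1$.

\begin{lemma}\label{lem:principal}
For all $g\in\F$,
\[ \sum_{Q\in T}\Big[\big(\gamma_Q(g)-c_Q(g)\cdot\gamma_Q(F)\big)^2+\lambda_Q(g)^2|\gamma_Q(F)|^2\Big]\mu(Q)\lesssim\he(g). \]
\end{lemma}

\begin{proof}
We cut $T$ into trees on which the part of $g$ transversal to $F$ supplies one more frame function. Take $h_P$ and $\beta_Q$ from Lemma \ref{lem:loc}. For $P\in T$, let
\[ v_P=h_P-c_P(h_P)\cdot F,\qquad\ell_P=|v_P|_P=\lambda_P(h_P). \]
The function $v_P$ is harmonic in $B_P$. Let $\Lambda>1$ be a constant to be chosen. If $\ell_P=0$, let $S_P=\{P\}$. Otherwise let $S_P$ be the largest tree in $T$ with top $P$ whose cubes satisfy
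\[ |v_P|_Q\le\Lambda\ell_P\qquad\text{and}\qquad\lambda_Q(v_P)\ge\ell_P/\Lambda . \]
Let $\mathcal R_P$ be the family of maximal cubes of $T\setminus S_P$ contained in $P$. Starting at the top of $T$ and repeating the construction at each cube of $\mathcal R_P$, we partition $T$ into trees $S_P$, $P\in\mathcal P$.

Fix $P\in\mathcal P$ and apply Lemma \ref{lem:loc} to the tree $S_P^+=S_P\cup\mathcal R_P$. It gives
\begin{equation}\label{eq:dec}
g':=g-c_P(h_P)\cdot F=v_P+w+e .
\end{equation}
Each cube lies in at most two of the trees $S_P^+$, so $\sum_{P\in\mathcal P}\beta(S_P^+)\lesssim\he(g)$.

\emph{Step 1: packing.} If $\ell_P>0$, each $R\in\mathcal R_P$ satisfies $\lambda_R(v_P)<\ell_P/\Lambda$ or $|v_P|_R>\Lambda\ell_P$. By Lemma \ref{lem:harm}(i), we can fix $\Lambda$ so large that
\[ \sum_{R\in\mathcal R_P}\lambda_R(v_P)^2\mu(R)\le\big(\Lambda^{-2}+C\Lambda^{2-q_1}\big)\ell_P^2\,\mu(P)\le\tfrac18\ell_P^2\,\mu(P). \]
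If $\ell_P=0$, the left side vanishes. By \eqref{eq:dec},
\[ \ell_R\le\lambda_R(v_P)+|w|_R+|e|_R+|g-h_R|_R . \]
The cubes of $\mathcal R_P$ are disjoint, so \eqref{eq:carl} and Lemma \ref{lem:loc} give
\[ \sum_{R\in\mathcal R_P}\ell_R^2\,\mu(R)\le\tfrac12\ell_P^2\,\mu(P)+C\beta(S_P^+). \]
When $P$ is the top of $T$, we have $\ell_P^2\mu(P)\lesssim|g|_P^2\mu(P)+\beta_P\lesssim\he(g)$. Summing over the finite family $\mathcal P$, we conclude that
\begin{equation}\label{eq:pack}
\sum_{P\in\mathcal P}\ell_P^2\,\mu(P)\lesssim\he(g).
\end{equation}

\emph{Step 2: one tree.} If $\ell_P>0$ and $Q\in S_P$, then
\[ \max\{|t|/\Lambda,\ |\xi|/A-\Lambda|t|\}\le|\xi\cdot F+t\,v_P/\ell_P|_Q\le A|\xi|+\Lambda|t| . \]
So $(F,v_P/\ell_P)$ is a $(k+1,A')$-frame on $S_P$, with $A'$ depending only on $A$ and $\Lambda$. By $(\mathrm S_{k+1})$,
\begin{equation}\label{eq:onS}
\sum_{Q\in S_P}\gamma_Q(f)^2\mu(Q)\lesssim\he(f),\qquad f\in\F .
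\end{equation}
If $\ell_P=0$, this holds by (T1). By \eqref{eq:onS}, (T1) and Lemma \ref{lem:harm}(ii), for $R\in S_P$ and $u$ harmonic in $B_R$,
\begin{equation}\label{eq:onSh}
\sum_{Q\in S_P,\,Q\subset R}\gamma_Q(u)^2\mu(Q)\lesssim|u|_R^2\,\mu(R).
\end{equation}
Taking $u=f_1,\dots,f_k$ shows that the family $|\gamma_Q(F)|^2\mu(Q)$, $Q\in S_P$, is Carleson.

The bracket in the lemma does not change when $g$ is replaced by $g'$. So it is at most a constant times $\gamma_Q(g')^2+|g'|_Q^2|\gamma_Q(F)|^2$. We sum over $S_P$ and treat the three terms of \eqref{eq:dec} separately. The term $v_P$ contributes at most $C\ell_P^2\mu(P)$, by \eqref{eq:onSh} and the bound $|v_P|_Q\le\Lambda\ell_P$. The term $w$ contributes at most $C\he(w)$, by \eqref{eq:onS} and \eqref{eq:carl}. The term $e$ contributes at most $C\sum_{Q\in S_P}|e|_Q^2\mu(Q)$, by (T1). The total is at most $C\ell_P^2\mu(P)+C\beta(S_P^+)$. Now sum over $\mathcal P$ and use \eqref{eq:pack}.
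\end{proof}

The next proof adapts the sector decomposition and stopping time of \cite{AHLMT}. In $\R^n$ one pairs the gradient of the test function with a constant vector. Here we pair it with the gradient of a function in the span of the frame.

\begin{lemma}\label{lem:carleson}
The family $|\gamma_Q(F)|^2\mu(Q)$, $Q\in T$, is Carleson.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Let $N_Q$ be the matrix with entries $\av{\Gamma(f_i,f_j)}Q$. By (H3), $\|N_Q\|\lesssim1$ on $T$.

\emph{Step 1: degenerate cubes.} Let $T_0$ consist of the cubes $Q\in T$ for which $N_Q$ has an eigenvalue less than $\sigma$, where $\sigma>0$ will be fixed shortly. Let $P\in T_0$, and choose $u=\xi\cdot F$ with $|\xi|=1$ and $\av{|\nabla u|^2}P<\sigma$. Fix $m$ with $2^{-m}A^2\le\frac12A^{-2}$. Consider the cubes $Q\in T$ that lie $n+m$ generations below $P$. If $B_{Q^{(m)}}\subset P$, then
\[ A^{-2}\le|u|_Q^2\le C\inf_Q\mathcal M(|\nabla u|^{q_0}1_P)^{2/q_0}+2^{-m}A^2 . \]
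So these cubes have total measure at most $C\sigma\mu(P)$. The others lie within distance $2\delta^nr_P$ of $X\setminus P$. By \eqref{eq:thin}, we can fix $\sigma$ and $n$ so that all these cubes together have measure at most $\frac12\mu(P)$. Iterating,
\[ \sum_{Q\in T_0,\,Q\subset P}\mu(Q)\le2(n+m)\mu(P). \]
As $|\gamma_Q(F)|\lesssim1$, the contribution of $T_0$ is Carleson.

\emph{Step 2: the test function.} For $Q\in T\setminus T_0$ with $\gamma_Q(F)\ne0$, let $\omega_Q=\gamma_Q(F)/|\gamma_Q(F)|$. Let $\tau\in(0,1)$ be small; implicit constants will not depend on it. Divide these cubes into at most $C(\tau)$ classes, in each of which $N_Q$ and $\omega_Q$ vary by at most $\tau$. It suffices to treat one class $\mathcal C$.

Fix $P\in\mathcal C$, and put $\zeta=N_P^{-1}\omega_P$ and $u=\zeta\cdot F$. Note that $|\zeta|\le1/\sigma$. Let $f$ be the function that Lemma \ref{lem:harm}(ii) associates with $\omega_P\cdot F$. Then $\he(f)\lesssim\mu(P)$ and $\av{\Gamma(f,u)}P=\omega_P\cdot N_P\zeta=1$. Take $b$ from (T2) with $r_i=\delta^lr_P$. By Lemma \ref{lem:harm}(iii),
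\[ |\av{\Gamma(b-f,u)}P|\lesssim\delta^l/t+t^\theta . \]
Fix $t$, and then $l$, so that the left side is at most $\frac12$. We obtain
\begin{equation}\label{eq:b}
\int_P\Gamma(b,u)\,d\mu\ge\tfrac12\mu(P),\qquad\he(b)+\sum_{Q\subset P}\gamma_Q(b)^2\mu(Q)\lesssim\mu(P).
\end{equation}

\emph{Step 3: stopping.} Call a cube $Q\in\mathcal C$, $Q\subset P$, \emph{bad} if $\lambda_Q(b)\le\tau$ and $|c_Q(b)\cdot\omega_Q|\le\tau$, and \emph{good} otherwise. On a good cube,
\[ \tau^2|\gamma_Q(F)|^2\le\lambda_Q(b)^2|\gamma_Q(F)|^2+\big(c_Q(b)\cdot\gamma_Q(F)\big)^2 . \]
By Lemma \ref{lem:principal} and \eqref{eq:b},
\begin{equation}\label{eq:good}
\sum_{Q\text{ good}}|\gamma_Q(F)|^2\mu(Q)\lesssim\tau^{-2}\mu(P).
\end{equation}
On a bad cube $R$, write $c=c_R(b)$ and
\[ \av{\Gamma(b,u)}R=c\cdot N_R\zeta+\av{\Gamma(b-c\cdot F,u)}R . \]
Since $R$ and $P$ are in the same class, $|N_R\zeta-\omega_R|\lesssim\tau$. So the first term is $O(\tau+\tau|b|_R)$. We estimate the second by Lemma \ref{lem:harm}(iii) on $R$, with $t=\sqrt\tau$. For some $\theta'>0$ this gives
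\[ |\av{\Gamma(b,u)}R|\lesssim\tau^{\theta'}\big(1+|b|_R+\av{|\nabla b|^2}R^{1/2}\big). \]
Let $W$ be the union of the maximal bad cubes. By the Cauchy--Schwarz inequality, \eqref{eq:carl} and \eqref{eq:b}, we have $|\int_W\Gamma(b,u)\,d\mu|\lesssim\tau^{\theta'}\mu(P)$. Fix $\tau$ so that this integral is at most $\frac14\mu(P)$. Then, by \eqref{eq:b}, H\"older's inequality and (H3),
\[ \tfrac14\mu(P)\le\int_{P\setminus W}\Gamma(b,u)\,d\mu\lesssim\mu(P)\Big(\frac{\mu(P\setminus W)}{\mu(P)}\Big)^{\frac12-\frac1{q_1}}. \]
Hence $\mu(W)\le(1-c_1)\mu(P)$ for a constant $c_1>0$.

Let $M$ be the maximum over $P\in\mathcal C$ of $\mu(P)^{-1}\sum_{Q\in\mathcal C,\,Q\subset P}|\gamma_Q(F)|^2\mu(Q)$. It is finite because $T$ is. The maximal bad cubes belong to $\mathcal C$, so \eqref{eq:good} gives $M\le C\tau^{-2}+(1-c_1)M$. This bounds $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Tb}]
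Assume $(\mathrm S_{k+1})$. By Lemma \ref{lem:carleson} and \eqref{eq:carl},
\[ \sum_{Q\in T}\big(c_Q(g)\cdot\gamma_Q(F)\big)^2\mu(Q)\lesssim\sum_{Q\in T}|g|_Q^2\,|\gamma_Q(F)|^2\mu(Q)\lesssim\he(g). \]
With Lemma \ref{lem:principal}, this proves $(\mathrm S_k)$. Starting from Lemma \ref{lem:base}, we reach $(\mathrm S_0)$ in $k_0$ steps.
\end{proof}

\section{Necessity of the sector condition}\label{sec:nec}

\subsection{Reduction to resolvent estimates}

\begin{theorem}\label{thm:main}
Let $\e$ be a diffusion form on a Harnack-type space. The following are equivalent.
\begin{enumerate}
\item $\e$ is sectorial.
\item $\e$ satisfies \emph{(PHI)}.
\item The semigroup of $\e$ has a kernel that satisfies \emph{(G)}.
\item There is $c_0>0$ such that $J_r^{B(x,2r)}1\ge c_0$ on $B(x,r)$ for all $x\in X$ and $r>0$.
\end{enumerate}
The constants in each condition are controlled by those in any other, together with $C_D$, $C_P$ and $C_1$.
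\end{theorem}

Condition (iv) says that the process does not leave balls faster than diffusively.

\begin{theorem}\label{thm:semigroup}
Let $P_t$ be any strongly continuous semigroup on $L^2(X,\mu)$, where the space is of Harnack type. Then $P_t$ has a kernel that satisfies \emph{(G)} if and only if
\[ P_tf=h\,\tilde P_t(f/h), \]
where $h$ and $h^*$ are measurable functions with $h\asymp h^*\asymp1$, and $\tilde P_t$ is the semigroup on $L^2(X,hh^*\mu)$ of a sectorial diffusion form. If $P_t1=P_t^*1=1$, one can take $h=h^*=1$.
\end{theorem}

Here $\he$ is again of Harnack type on $L^2(X,hh^*\mu)$, with a comparable intrinsic distance. Since condition (i) is linear in $\sk$, Theorem \ref{thm:main} has the following consequence.

\begin{corollary}
If two diffusion forms $\e_1,\e_2$ satisfy \emph{(PHI)}, then so does every diffusion form whose skew-symmetric part is a linear combination of theirs. In particular, $\e$ satisfies \emph{(PHI)} if and only if $\e^*$ does.
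\end{corollary}

\begin{remark}
(i) Necessity fails for time-dependent forms. The kernel of $\Delta+(\cos t)\partial_1$ on $\R^n$ is the Gauss kernel translated by $\sin t-\sin s$, so it has Gaussian bounds. Yet a non-zero constant drift is not sectorial.

(ii) The proof uses (H2) and (H3), so it does not cover fractals with sub-Gaussian estimates. We also do not claim that the sector condition is necessary for the elliptic Harnack inequality or the boundary Harnack principle.
\end{remark}

Both theorems rest on the next proposition, in which no form is given in advance.

\begin{proposition}\label{prop:res}
Let $J_r=(I-r^2L)^{-1}$, where $L$ generates a positive, strongly continuous contraction semigroup on $L^2(X,\mu)$. Suppose that, for all $r>0$, the operators $J_r,J_r^*$ map $L^2$ into $\F$ and satisfy \eqref{eq:coer}, that $J_r1=J_r^*1=1$, and that
\begin{equation}\label{eq:tail}
J_r1_E\le Ce^{-c\,d(\cdot,E)/r}\qquad\text{for all Borel sets } E .
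\end{equation}
Then $\he(J_{r_j}f)\lesssim\he(f)$, and the limit
\[ \e'(f,g)=\lim_{j\to\infty}r_j^{-2}(f-J_{r_j}f,g) \]
exists, for all $f,g\in\F$. It is a sectorial diffusion form whose semigroup is $e^{tL}$.
\end{proposition}

\begin{proof}
Let $Q$ be a cube, $r=r_Q$ and $f\in\F$. Put $f_0=f-\av f{B_Q}$ and $\rho=\frac c2d(\cdot,Q)/r$, with $c$ as in \eqref{eq:tail}. Splitting $X$ along the balls $B_{Q^{(m)}}$ and using doubling,
\[ I_Q:=\int f_0^2e^{-\rho}d\mu\lesssim r^2\mu(Q)\sum_{m\ge0}C^me^{-c'\delta^{-m}}\osc(f;B_{Q^{(m)}})^2\lesssim r^2\mu(Q)|f|_Q^2 . \]
By \eqref{eq:tail}, $J_re^\rho\lesssim1$ on $Q$. So $(J_rf_0)^2\lesssim J_r(f_0^2e^{-\rho})$ on $Q$, and hence $\int_Q(f-J_rf)^2d\mu\lesssim I_Q$.

The function $V=f^2-2fJ_r^*f+J_r^*(f^2)$ does not change when $f$ is replaced by $f_0$. By Jensen's inequality,
\[ (f-J_r^*f)^2\le V\le2f_0^2+2J_r^*(f_0^2). \]
Since $\int_QJ_r^*(f_0^2)\,d\mu=\int f_0^2\,J_r1_Q\,d\mu$, we get $\int_QV\,d\mu\lesssim I_Q$. Thus the seminorms
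\[ \gamma_Q(f)=r_Q^{-1}\av{(f-J_{r_Q}f)^2}Q^{1/2} \]
satisfy (T1), and so do their analogues for $J^*$. Moreover, $\int V\,d\mu=2(f-J_rf,f)$. Summing over one generation and using \eqref{eq:carl} and \eqref{eq:coer}, we find that $b=J_{r_i}f$ satisfies
\[ \he(b)+r_i^{-2}\|b-f\|^2\lesssim\he(f). \]
Also $b-J_rb=-r^2J_rLb=(r/r_i)^2J_r(f-b)$, which gives the second half of (T2). The same applies to $J^*$. By Theorem \ref{thm:Tb},
\begin{equation}\label{eq:sq}
\sum_{j\in\Z}r_j^{-2}\big(\|f-J_{r_j}f\|^2+\|f-J_{r_j}^*f\|^2\big)\lesssim\he(f).
\end{equation}

Let $a_j=r_j^{-2}(f-J_{r_j}f,g)$. Clearly $a_j\to0$ as $j\to-\infty$. The resolvent identity gives
\[ a_{j+1}-a_j=\big(r_{j+1}^{-2}-r_j^{-2}\big)\,\big(f-J_{r_{j+1}}f,\ g-J_{r_j}^*g\big). \]
By \eqref{eq:sq}, $\sum_j|a_{j+1}-a_j|\lesssim\he(f)^{1/2}\he(g)^{1/2}$. So $\e'(f,g)$ exists and obeys the same bound. By \eqref{eq:coer} and the lower semicontinuity of $\he$, we have $\e'(f,f)\gtrsim\he(f)$.

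Suppose that $f,g\in\Fc(X)$ and that $f$ equals a constant $a$ within distance $\epsilon$ of the support of $g$. Since $J_r1=J_r^*1=1$,
\[ (f-J_rf,g)=-\int g\,J_r(f-a)\,d\mu,\qquad(g-J_rg,f)=-\int(f-a)J_rg\,d\mu . \]
We have $(J_ru)^2\le J_r(u^2)\,J_r1_{\{u\ne0\}}$ for any $u$. So by \eqref{eq:tail} both integrals are $O(e^{-c'\epsilon/r})$ as $r\to0$, which proves (D2). Finally, $\e'(u,g)=(-Lu,g)$ for $u$ in the domain of $L$. Hence $J_r$ is the resolvent of $\e'$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:semigroup}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the resolvent of $\e$ satisfies \eqref{eq:tail} and $J_r1=J_r^*1=1$. Then Proposition \ref{prop:res} applies. For $f,g\in\Fc(X)$ we have $J_{r_j}f\to f$ weakly in $\F$, so $\e'(f,g)=\lim\e(J_{r_j}f,g)=\e(f,g)$ by (D3). Thus these properties of the resolvent imply (i).

\emph{(i) implies (ii)} by Proposition \ref{prop:suff}.

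\emph{(ii) implies (iv).} Let $B=B(x,2r)$. The function $1-e^{t/r^2}(1-J_r^B1)$ is a non-negative solution in $(-4r^2,0)\times B$, and it is at least $\frac12$ for $t<-2r^2$. Apply (PHI) and let $t\uparrow0$.

\emph{(iv) implies (i).} By \eqref{eq:max}, a bounded non-negative $r$-solution $v$ in $B(x,2r)$ satisfies
\begin{equation}\label{eq:decay}
\sup_{B(x,r)}v\le(1-c_0)\sup_{B(x,3r)}v .
\end{equation}
Iterating this for $v=J_r1_E$ gives \eqref{eq:tail}, first for bounded $E$ and then for all $E$. Iterating it for $v=1-J_r1_{B(o,R)}$ and letting $R\to\infty$ gives $J_r1=1$.

It remains to show that $J_r^*1=1$. Let $f=1_{B(o,\rho)}$ and $g=1_{B(o,2R)}$ with $R>\rho+4r$, and let $B\supset B(o,3R)$ be a ball. On the shell $\{R\le d(o,\cdot)\le R+r\}$ we have $J_r^Bf\le Ce^{-c(R-\rho)/r}$ by \eqref{eq:tail}, and $J_r^Bg\ge c_0$ by (iv). So, with $\epsilon=Cc_0^{-1}e^{-c(R-\rho)/r}$ and $k=\epsilon g-f$, the function $u=J_r^Bk$ is non-negative on the shell. Outside $B(o,R)$ we have $k\ge0$. Testing \eqref{eq:res} with $u^-1_{X\setminus B(o,R)}$ shows that $u\ge0$ there too.

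Take cutoffs $\chi\le\zeta$, where $\chi\in\Fc(B)$ equals $1$ near $\overline{B(o,R)}$ and $\zeta\in\Fc(X)$ equals $1$ near $\overline B$. Lemma \ref{lem:calc}(ii), applied outside $\overline{B(o,R)}$, gives $r^2\e(u,\zeta-\chi)\le(k-u,\zeta-\chi)$. Also $r^2\e(u,\chi)=(k-u,\chi)$, and $\e(u,\zeta)=0$ by (D2). Hence $\int(k-u)\,d\mu\ge0$, that is,
\[ \int(f-J_r^Bf)\,d\mu\le\epsilon\int(g-J_r^Bg)\,d\mu\le\epsilon\,\mu(B(o,2R)). \]
Let $B\uparrow X$ and then $R\to\infty$. Volume growth is polynomial, so $\int J_rf\,d\mu=\int f\,d\mu$. As $\rho$ is arbitrary, $J_r^*1=1$.

\emph{(i) implies (iii).} By the above, $\e$ and $\e^*$ satisfy (PHI), $P_t1=1$, and \eqref{eq:tail} holds. If $\rho$ is $c'/r$-Lipschitz with $c'$ small, then \eqref{eq:tail} and $J_r1=1$ give $J_re^\rho\asymp e^\rho$. Since $P_tJ_r\le e^{t/r^2}J_r$ on non-negative functions, $P_te^\rho\lesssim e^{t/r^2}e^\rho$. Take $\rho=-c'd(\cdot,E)/r$ and optimize in $r$ to get
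\begin{equation}\label{eq:gt}
P_t1_E\le Ce^{-c\,d(\cdot,E)^2/t}.
\end{equation}
For bounded integrable $f\ge0$, (PHI) shows that $P_tf$ is continuous and that $P_tf(x)\lesssim\|f\|_1/\mu(B(x,\sqrt t))$. So $P_t$ has a kernel, and $p(\cdot,x,\cdot)$ solves the adjoint equation. By (PHI) for $\e^*$,
\[ p(t,x,y)\lesssim P_{2t}1_{B(y,\sqrt t)}(x)\big/\mu(B(y,\sqrt t)), \]
and \eqref{eq:gt} gives the upper bound in (G). By \eqref{eq:gt} and $P_t1=1$, there is $y_0\in B(x,C\sqrt t)$ with $p(t/2,x,y_0)\gtrsim1/\mu(B(x,\sqrt t))$. Chaining (PHI) for $\e^*$ along a geodesic from $y_0$ to $y$ gives the lower bound.

\emph{(iii) implies (i).} Since $J_r=\int_0^\infty e^{-s}P_{sr^2}\,ds$, the upper bound gives \eqref{eq:tail}. The lower bound shows that $v=1-J_r1$ has supremum $M<1$. Now $v$ is the decreasing limit of the functions $1-J_r^B1$. Their energy on any fixed ball is bounded, by \eqref{eq:energy} with $\alpha=2$ and a local constant from (D3), applied to $e^{t/r^2}(1-J_r^B1)$. So $v$ is an $r$-solution in $X$. Letting $B\uparrow X$ in \eqref{eq:max} gives $v\le Mv$, whence $v=0$. In the same way $J_r^*1=1$.
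\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semigroup}]
The ``if'' part follows from Theorem \ref{thm:main}. Conversely, assume (G). Then $P_t1\asymp P_t^*1\asymp1$. Let $h$ and $h^*$ be weak$^*$ limit points in $L^\infty$ of $T^{-1}\int_0^TP_t1\,dt$ and $T^{-1}\int_0^TP_t^*1\,dt$ as $T\to\infty$. They satisfy $P_th=h$ and $P_t^*h^*=h^*$. The semigroup $h^{-1}P_th$ on $L^2(X,hh^*\mu)$ satisfies (G), and both it and its adjoint preserve $1$. So we may assume that $P_t1=P_t^*1=1$.

As above, \eqref{eq:tail} holds. By (G) and (H1), $p(t,x,y)\ge c\,\hat p(ct,x,y)$. For $u$ in the domain of the generator $L$,
\[ (-Lu,u)=\lim_{t\to0}\frac1{2t}\iint(u(x)-u(y))^2p(t,x,y)\,d\mu\,d\mu\gtrsim\lim_{t\to0}\frac1t(u-e^{t\Delta}u,u). \]
So $u\in\F$ and $\he(u)\lesssim(-Lu,u)$. The same holds for $L^*$. Taking $u=J_rf$ and $u=J_r^*f$ gives \eqref{eq:coer}. Now apply Proposition \ref{prop:res}.
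\end{proof}

\section{Boundary Harnack principle}\label{sec:BHP}

\subsection{Inner uniform domains}

Let $\Omega\subsetneq X$ be a domain. Let $d_\Omega$ be its inner metric, $\widetilde\Omega$ its completion, and $\delta_\Omega=d(\cdot,X\setminus\Omega)$. For $x\in\widetilde\Omega$, put $B_\Omega(x,r)=\{y\in\Omega:d_\Omega(x,y)<r\}$. The domain is \emph{inner uniform} if any $x,y\in\Omega$ are joined by a curve in $\Omega$ of length at most $C_ud_\Omega(x,y)$ whose points $z$ satisfy $\delta_\Omega(z)\ge c_u\min\{d_\Omega(x,z),d_\Omega(z,y)\}$.

The following properties hold for $s\le c\operatorname{diam}(\Omega,d_\Omega)$. See \cite{GSC} and \cite[Section 3.3]{LSC1}.
\begin{itemize}
\item[(U1)] Every ball $B_\Omega(x,s)$ contains a point $x_s$ with $\delta_\Omega(x_s)\ge cs$.
\item[(U2)] For $x\in\Omega$, the component of $B(x,s)\cap\Omega$ that contains $x$ lies in $B_\Omega(x,Cs)$.
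\item[(U3)] For $\xi\in\widetilde\Omega\setminus\Omega$, each $x\in B_\Omega(\xi,8s)$ is joined to $\xi_s$ by a Harnack chain of at most $C\log(2+s/\delta_\Omega(x))$ balls in $B_\Omega(\xi,Cs)$.
\end{itemize}

Let $V=B_\Omega(\xi,R)$. A bounded $u\in\Fl(V)$ is a \emph{solution with Dirichlet boundary condition} in $V$ if $\e(u,\phi)=0$ for all $\phi\in\Fc(V)$, and $\eta u\in\F^0(\Omega)$ for every $d_\Omega$-Lipschitz $\eta$ that vanishes outside some $B_\Omega(\xi,R')$ with $R'<R$. Under (PHI), such a function is continuous in $V$.

\begin{theorem}\label{thm:BHP}
Let $\e$ satisfy one of the conditions of Theorem \ref{thm:main}, and let $\Omega$ be inner uniform. There are $A_0,A_1$, depending only on $C_D,C_P,C_1,K,c_u,C_u$, with the following property. Let $\xi\in\widetilde\Omega\setminus\Omega$ and $0<r<\operatorname{diam}(\Omega,d_\Omega)/A_0$. If $u,v$ are positive solutions with Dirichlet boundary condition in $B_\Omega(\xi,A_0r)$, then
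\[ \frac{u(x)}{u(x')}\le A_1\frac{v(x)}{v(x')}\qquad\text{for all } x,x'\in B_\Omega(\xi,r). \]
\end{theorem}

\begin{proof}
Given \eqref{eq:weak}, we can follow the box argument of \cite{BB,Aik}, in the version without Green functions found in \cite{DS,Hara}.

Let $f$ be a solution with Dirichlet boundary condition, let $k\ge0$ and $\rho\le8r$, and suppose that $f\le k$ on $B_\Omega(\xi,\rho)\cap\{\delta_\Omega\ge s\}$. We claim that, if $C_2s<\rho$,
\begin{equation}\label{eq:box}
\sup_{B_\Omega(\xi,\rho-C_2s)}(f-k)^+\le(1-c)\sup_{B_\Omega(\xi,\rho)}(f-k)^+ .
\end{equation}
Let $x\in B_\Omega(\xi,\rho-C_2s)$ and $B=B(x,C_3s)$. By (U1), we can choose $C_3$ so that $\frac12B$ contains a ball of radius $s$ on which $\delta_\Omega\ge s$. By (U2), we can then choose $C_2$ so that the component $D$ of $B\cap\Omega$ containing $x$ lies in $B_\Omega(\xi,\rho)$. If $\eta$ is Lipschitz with compact support in $B$, then $\eta1_D$ is $d_\Omega$-Lipschitz. Hence $f1_D$ and $w=(f1_D-k)^+$ belong to $\Fl(B)$.

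A non-negative $\psi\in\Fc(B)$ that is bounded by a multiple of $w$ belongs to $\F^0(D)$. So $\e(w,\psi)=\e(f1_D,\psi)=0$ by (D2) and \eqref{eq:disj}. By Lemma \ref{lem:calc}(ii), the function $\sup_Bw-w$ satisfies the hypothesis of \eqref{eq:weak}. Since $w$ vanishes on a fixed proportion of $\frac12B$, we get $w(x)\le(1-c)\sup_Bw$. This proves \eqref{eq:box}.

Normalize $u(\xi_r)=v(\xi_r)=1$. By (U3) and the Harnack inequality, on $B_\Omega(\xi,8r)$ both functions lie between $c(\delta_\Omega/r)^\gamma$ and $C(r/\delta_\Omega)^\gamma$, for some $\gamma>0$. Let $Y(\rho)=\sup_{B_\Omega(\xi,\rho)}v$. By \eqref{eq:box} with $k=C(r/s)^\gamma$,
\[ Y(\rho-C_2s)\le(1-c)Y(\rho)+C(r/s)^\gamma . \]
The iteration lemma gives $Y(4r)\lesssim1$.

Now let $s_j=2^{-j}\delta_\Omega(\xi_r)$ and $\rho_j=(1+2^{-j/2})r$. Let $t_j$ be the supremum of $v/u$ on $B_\Omega(\xi,\rho_j)\cap\{\delta_\Omega\ge s_j\}$. Then $t_0\lesssim1$. Apply \eqref{eq:box} to $f=v-t_ju$ with $k=0$ and $s=s_j$, a total of $\lfloor(\rho_j-\rho_{j+1})/(C_2s_j)\rfloor$ times. We get $v-t_ju\le C\exp(-c2^{j/2})$ on $B_\Omega(\xi,\rho_{j+1})$, and therefore
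\[ t_{j+1}\le t_j+C2^{j\gamma}\exp(-c2^{j/2}). \]
So $\sup_jt_j\lesssim1$, that is, $v\lesssim u$ on $B_\Omega(\xi,r)$. Exchange $u$ and $v$ to finish.
\end{proof}

Theorem \ref{thm:intro} is a special case of Theorems \ref{thm:main} and \ref{thm:BHP}.

\subsection{Dirichlet heat kernel estimates}

Let $\Omega$ be unbounded and inner uniform. Let $\varphi$ be its harmonic profile for $\he$, that is, a positive harmonic function in $\Omega$ with Dirichlet boundary condition. Gyrya and Saloff-Coste (\cite{GSC}) proved that $\int_\Omega|\nabla f|^2\varphi^2d\mu$ defines a Harnack-type space $(\widetilde\Omega,\varphi^2\mu)$ with intrinsic distance $d_\Omega$. They deduced that the Dirichlet heat kernel of $\he$ in $\Omega$ is bounded above and below, with different constants $c,C$, by
\begin{equation}\label{eq:GSC}
\frac{C\,\varphi(x)\varphi(y)}{\int_{B_\Omega(x,\sqrt t)}\varphi^2d\mu}\ e^{-c\,d_\Omega(x,y)^2/t}.
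\end{equation}
We can now describe all semigroups with this behavior.

\begin{corollary}
A strongly continuous semigroup $P_t$ on $L^2(\Omega,\mu)$ has a kernel with upper and lower bounds of the form \eqref{eq:GSC} if and only if $P_tf=k\tilde P_t(f/k)$, where $k\asymp k^*\asymp\varphi$ and $\tilde P_t$ is the semigroup on $L^2(\Omega,kk^*\mu)$ of a sectorial diffusion form on $(\widetilde\Omega,\varphi^2\mu)$.
\end{corollary}

\begin{proof}
The bounds \eqref{eq:GSC} for $P_t$ are the bounds (G) for $\varphi^{-1}P_t\varphi$ on $(\widetilde\Omega,\varphi^2\mu)$. Apply Theorem \ref{thm:semigroup}, and put $k=\varphi h$ and $k^*=\varphi h^*$.
\end{proof}

\end{document}
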